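\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\KN}{\mathbin{\bigcirc\mspace{-15mu}\wedge\mspace{3mu}}}

\begin{document}

\title[Expanders and tangent cones with WPIC1]{Gradient expanding Ricci solitons and tangent cones with weakly PIC1 curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study gradient expanding Ricci solitons and noncollapsed limit spaces of dimension $n\ge 4$ under the weakly PIC1 condition (WPIC1). We prove that every complete expander with WPIC1 has nonnegative complex sectional curvature, with no assumption on its geometry at infinity. We then show that a complete WPIC1 manifold with Euclidean volume growth has a unique asymptotic cone, and that this cone is a nonnegatively curved Alexandrov space. The same holds for the tangent cone at every point of a noncollapsed limit of manifolds with a lower PIC1 bound. Uniqueness needs only a lower bound on the $(n-2)$-th intermediate Ricci curvature; it is known to fail under a lower Ricci bound.
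\end{abstract}
\maketitle

\section{Introduction}

By an {\em expander} we mean a complete connected gradient expanding Ricci soliton $(M^n,g,f)$, scaled so that
\begin{equation}\label{eq:soliton}
Rc+\na^2 f=-\tfrac12 g .
\end{equation}
Expanders model the way the Ricci flow smooths out a cone. They therefore carry information about manifolds at very large scales and about limit spaces at very small scales.

Let $n\ge4$ and extend $g$ and $Rm$ complex linearly. For a complex plane $v=x\wedge y$, put
\[
Rm(v)=Rm(x,y,\bar x,\bar y),\qquad q(v)=g(x,x)g(y,y)-g(x,y)^2 .
\]
The curvature is {\em weakly PIC1} (WPIC1) if $Rm(v)\ge0$ whenever $q(v)=0$. It is {\em weakly PIC2} (WPIC2), or has {\em nonnegative complex sectional curvature}, if $Rm(v)\ge 0$ for all planes. Both conditions are preserved by the Ricci flow on compact manifolds \cite{BS,Br}. WPIC2 implies nonnegative sectional curvature. WPIC1 does not, but it implies $Rc\geq 0$, and its three-dimensional counterpart is exactly $Rc\ge0$.

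On ancient solutions, curvature conditions tend to improve by themselves. B.-L. Chen \cite{Chen} proved that complete ancient solutions in dimension three have nonnegative sectional curvature. Bamler, Cabezas-Rivas and Wilking \cite{BCW} and Li and Ni \cite{LN} showed that ancient solutions with WPIC1 have WPIC2; see \cite{ChoLi,BT} for uniformly positive isotropic curvature. Cao and Xie \cite{CX24} obtained improvements of this type for four-dimensional ancient solutions and solitons with nonnegative isotropic curvature. Their method is to measure the failure of the stronger condition by a Lipschitz function, to use the weaker condition to control the reaction term in its evolution, and to conclude by Chen's Liouville-type lemma. On a solution with finite past, that lemma bounds the failure only by $C/t$. In a later paper \cite{CX25}, they proved analogues of such pinching results for expanders which are asymptotic to cones with smooth cross-section.

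The cones that occur in geometry need not be smooth. If $Rc\ge0$ and the volume growth is Euclidean, every asymptotic cone is a metric cone by Cheeger and Colding \cite{CC96}. It may depend on the sequence of scales, as Perelman \cite{Pe} showed, and Colding and Naber \cite{CN} constructed nonunique tangent cones in every dimension $n\ge3$. Uniqueness is classical for nonnegative sectional curvature, and Colding and Minicozzi \cite{CM} proved it for Ricci-flat manifolds having one smooth asymptotic cone. Schulze and Simon \cite{SS} showed that, for bounded nonnegative curvature operator, the asymptotic cone is resolved by an expander; see also Deruelle \cite{De}. Following work of Deruelle, Schulze and Simon \cite{DSS}, Chan, Lee and Peachey \cite{CLP} proved that each asymptotic cone of a WPIC1 manifold with Euclidean volume growth is resolved by a WPIC1 expander. For recent progress on the related pinching problem, see \cite{DLSST}.

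To our knowledge, the following problem has remained open: {\em do the cones arising under WPIC1 behave as under a Ricci bound, or as under a sectional curvature bound? That is, are they unique, and are they and the expanders resolving them nonnegatively curved?} We answer both questions affirmatively for all $n\ge4$.

Our first result is an analogue of the curvature improvements of \cite{CX24} for arbitrary expanders.

\begin{thm}\label{thm:expander}
Let $(M^n,g,f)$, $n\ge4$, be a complete gradient expanding Ricci soliton.
\begin{itemize}
\item[(a)] If $g$ has WPIC1, then it has nonnegative complex sectional curvature.
\item[(b)] If $g$ has 2-nonnegative curvature operator, then it has nonnegative curvature operator.
\end{itemize}
\end{thm}

\begin{rmk}
No curvature decay is assumed, and the asymptotic cone may be singular. This is the difference from \cite{CX25}, and it is what the next theorem requires.
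\end{rmk}

Let $I$ be the curvature tensor of the unit sphere. A {\em noncollapsed limit} is a pointed Gromov--Hausdorff limit of complete manifolds $(M_i^n,g_i,p_i)$ with a uniform lower Ricci bound and $\inf_i\Vol B(p_i,1)>0$.

\begin{thm}\label{thm:cones}
Let $n\ge4$, and let $Y$ be either
\begin{itemize}
\item[(i)] an asymptotic cone of a complete WPIC1 manifold $(M^n,g)$ with Euclidean volume growth, or
\item[(ii)] a tangent cone at a point of a noncollapsed limit of $n$-manifolds on which $Rm+KI$ is WPIC1, for a fixed $K\geq 0$.
\end{itemize}
Then $Y$ does not depend on the sequence of scales, and it is an Alexandrov space of nonnegative curvature. Moreover, $Y$ is the asymptotic cone of an $n$-dimensional expander with nonnegative complex sectional curvature.
\end{thm}

The uniqueness assertion holds more generally. We write $Rc_k\ge-kK$ if $\sum_{j=1}^kRm(e_0,e_j,e_0,e_j)\ge-kK$ for all orthonormal $e_0,\dots,e_k$.

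\begin{thm}\label{thm:unique}
Let $n\ge3$. A complete $n$-manifold with $Rc_{n-2}\ge0$ and Euclidean volume growth has a unique asymptotic cone. A noncollapsed limit of $n$-manifolds with $Rc_{n-2}\ge-(n-2)K$ has a unique tangent cone at every point.
\end{thm}

\begin{rmk}
By \cite{Pe,CN}, $Rc_{n-2}$ cannot be replaced by $Rc_{n-1}=Rc$. By \cite{CN}, the uniqueness in Theorem \ref{thm:cones} also fails for $n=3$.
\end{rmk}

The paper is arranged as follows. Section 2 contains the algebra of WPIC1 tensors and the results we quote. In Section 3 we prove a Liouville lemma on expanders, which takes the place of Chen's lemma, and deduce Theorem \ref{thm:expander}. Section 4 proves Theorem \ref{thm:unique}, and Section 5 proves Theorem \ref{thm:cones}. We close with some comments in Section 6.

\section{Preliminaries}

Throughout, $R$ is the scalar curvature and $C$ is a positive constant that may change from line to line.

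\subsection{The WPIC1 condition}

We normalize the Hermitian norm so that $I(v)=|v|^2$. By Takagi's factorization, a complex plane has a unitary basis $x,y$ with $g(x,y)=0$ and $g(x,x),g(y,y)\geq 0$. Thus, up to a phase, a plane with $|v|=1$ is $v=x\wedge y$ with
\begin{equation}\label{eq:normal}
x=\cos\alpha\, e_1+i\sin\alpha\, e_2,\qquad y=\cos\beta\, e_3+i\sin\beta\, e_4 ,
\end{equation}
where $\{e_j\}$ is a real orthonormal basis and $\alpha,\beta\in[0,\pi/4]$. Here $q(v)=\cos2\alpha\cos2\beta$. We also set
\[
x'=\sin\alpha\, e_1-i\cos\alpha\, e_2,\qquad y'=\sin\beta\, e_3-i\cos\beta\, e_4,\qquad v'=x'\wedge y' .
\]
Then $x,y,x',y',e_5,\dots,e_n$ is a unitary basis, and $q(v')=q(v)$. Part (d) below is a variant of an estimate in \cite{BCW}.

\begin{lem}\label{lem:algebra}
Let $Rm$ be a WPIC1 curvature tensor on $\R^n$, $n\ge4$, and let $v$ be a complex plane with $|v|=1$. With $C=C(n)$, we have
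\begin{itemize}
\item[(a)] $|Rm(a,b,a,b)|\le Rc(a,a)|b|^2$ for real $a,b$; hence $Rc\ge0$ and $|Rm|\le CR$;
\item[(b)] $Rm(v)\ge-CR\,|q(v)|^{1/2}$;
\item[(c)] $Rm(v)\ge-C\sqrt{R\,Rc(\nu,\nu)}$ for every real unit vector $\nu$;
\item[(d)] $2(Rc\KN g)(v)\le R+2Rm(v)-2Rm(v')$.
\end{itemize}
\end{lem}

\begin{proof}
Write $K_{ij}=Rm(e_i,e_j,e_i,e_j)$. Applying WPIC1 to $(e_i+ie_j)\wedge e_k$ gives
\begin{equation}\label{eq:pair}
K_{ik}+K_{jk}\ge0\qquad\text{for distinct } i,j,k .
\end{equation}

(a) Let $|a|=1$. By \eqref{eq:pair}, any two of the $n-1\ge3$ eigenvalues of $Rm(a,\cdot,a,\cdot)$ on $a^\perp$ have nonnegative sum. So the largest is at most the trace $Rc(a,a)$, and the smallest is at least minus the largest.

(b) We may assume $\cos2\alpha\le\cos2\beta$ in \eqref{eq:normal}. The null vector $z=(e_1+ie_2)/\sqrt2$ satisfies $|x-z|\le\cos2\alpha\le|q(v)|^{1/2}$, and $Rm(z\wedge y)\ge0$. Now use (a).

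(c) Put $\sigma=Rc(\nu,\nu)$. For real unit vectors $a,b$ and $t>0$, apply (a) to $\nu\pm ta$ and subtract. This gives
\[
4t\,|Rm(\nu,b,a,b)|\le 2\sigma+2t^2R ,
\]
so $|Rm(\nu,b,a,b)|\le\sqrt{R\sigma}$. By polarization in $b$ and the first Bianchi identity,
\begin{equation}\label{eq:radial}
|Rm(\nu,\cdot,\cdot,\cdot)|\le C\sqrt{R\sigma}.
\end{equation}
The projection of $v$ to $\wedge^2\nu^\perp$ can be written as $x_1\wedge y_1$, with $x_1,y_1\perp\nu$, $g(x_1,y_1)=0$ and $|x_1|,|y_1|\le1$. Choose $\zeta\in\C$ with $\zeta^2=-g(x_1,x_1)$, and let $w=(x_1+\zeta\nu)\wedge y_1$. Then $q(w)=0$, so $Rm(w)\ge0$. Since $v-w$ is the wedge product of $\nu$ with a bounded vector, \eqref{eq:radial} gives $|Rm(v)-Rm(w)|\le C\sqrt{R\sigma}$.

(d) We have $(Rc\KN g)(v)=Rc(x,\bar x)+Rc(y,\bar y)$. Taking traces in the unitary basis above,
\[
R-2(Rc\KN g)(v)+2Rm(v)=2Rm(v')+\sum_{p\ge5}\sum_{j\ne p}w_jK_{jp},
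\]
where $(w_1,\dots,w_4)=2(\sin^2\alpha,\cos^2\alpha,\sin^2\beta,\cos^2\beta)$ and $w_j=1$ for $j\ge5$. For each $p$, the weights lie in $[0,2]$ and add up to at least $4$. If some $K_{jp}$ equals $-\kappa<0$, then all the others are at least $\kappa$ by \eqref{eq:pair}. Hence each inner sum is nonnegative.
\end{proof}

Let $Q(Rm)=2(Rm^2+Rm^\sharp)$ be the reaction term in $\partial_tRm=\Delta Rm+Q(Rm)$. For $c\in\R$ one has (see \cite{BW})
\begin{equation}\label{eq:shift}
Q(Rm+cI)=Q(Rm)+2c\,Rc\KN g+2(n-1)c^2I .
\end{equation}

\begin{lem}[{\bf Wilking \cite{Wi}}]\label{lem:Wilking}
Let $T$ be an algebraic curvature tensor. If $v\in\wedge^2\C^n$ minimizes $w\mapsto T(w)$ on its $\mathrm{SO}(n,\C)$-orbit, then $Q(T)(v)\ge0$.
\end{lem}

\subsection{Expanders with nonnegative Ricci curvature}

Put $F=-f$ and $\Delta_f=\Delta+\na_{\na F}$. After adding a constant to $F$, the standard soliton identities \cite{Ha} read
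\begin{gather}
\Delta F=R+\tfrac n2,\qquad R+|\na F|^2=F,\qquad \na R=-2Rc(\na F),\label{eq:identities}\\
\Delta_fRm=-Rm-Q(Rm).\label{eq:Rm}
\end{gather}
The following facts are well known; for the volume growth, see also \cite{CaN}.

\begin{lem}\label{lem:basic}
Let $(M^n,g,f)$ be an expander with $Rc\ge0$. Then $F$ has a unique minimum point $p$. With $\rho=d(p,\cdot)$,
\[
0\le R\le R(p),\qquad \rho/2\le|\na F|\le\sqrt F\le\rho/2+\sqrt{R(p)} ,
\]
and $M$ has Euclidean volume growth.
\end{lem}

\begin{proof}
Since $\na^2F\ge\frac12g$, the minimum point exists and is unique, and $|\na F|\ge\rho/2$. By \eqref{eq:identities}, $R$ is nonincreasing along the gradient lines of $F$, all of which emanate from $p$. Also $|\na F|^2\le F$ and $F(p)=R(p)$. This proves the inequalities.

Integrating $\Delta F$ against $e^{-\tau F}$ and using \eqref{eq:identities}, we find
\[
\frac{d}{d\tau}\Big(\tau^{n/2}\int_Me^{-\tau F}\Big)=-(1+\tau)\tau^{n/2-1}\int_MRe^{-\tau F}\le0 .
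\]
As $F\geq\rho^2/4$, the quantity $\tau^{n/2}\int_M e^{-\tau\rho^2/4}$ stays bounded away from zero as $\tau\to0$. Its limit is $(4\pi)^{n/2}$ times the asymptotic volume ratio.
\end{proof}

\subsection{Some facts about noncollapsed spaces}

We use the following results of Colding \cite{Co} and Cheeger and Colding \cite{CC96,CC97}. Along a noncollapsed sequence, the volume measures converge to the Hausdorff measure $\mathcal H^n$. Tangent cones of the limit are metric cones, and so are asymptotic cones when $Rc\ge0$ and the volume growth is Euclidean. We also need the next four results.

\begin{lem}[{\bf Segment inequality \cite{CC96}}]\label{lem:segment}
Let $M^n$ be complete with $Rc\ge-(n-1)K$, let $Kt^2\le1$, and let $m_t$ be the normalized volume measure on $B(p,t)$. For $\mu\ge0$, let $\mathcal F_\mu(y,z)$ be the integral of $\mu$ over the minimal geodesic from $y$ to $z$, which is unique for almost every pair. Then
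\[
\iint\mathcal F_\mu\,dm_t\,dm_t\le C(n)\,t\int\mu\,dm_{2t}.
\]
\end{lem}

\begin{lem}[{\bf Jiang--Naber \cite{JN}}]\label{lem:JN}
If $M^n$ is complete, $Rc\ge-(n-1)$ and $\Vol B(p,1)\ge v_0>0$, then $\int_{B(p,1)}|Rc|^{s}\le C(n,v_0,s)$ for every $0<s<1$.
\end{lem}

\begin{lem}[{\bf Lai \cite{Lai}}]\label{lem:Lai}
Given $n\ge 4$ and $v_0>0$, there are $T,C>0$ with the following property. Suppose $(M^n,g)$ is complete, $s>4$, $Rm+I$ is WPIC1 on $B(p,s)$, and $\Vol B(x,1)\ge v_0$ for all $x\in B(p,s-1)$. Then there is a Ricci flow on $B(p,s-2)\times[0,T]$ starting from $g$, along which $|Rm|\le C/t$ and $Rm+CI$ is WPIC1.
\end{lem}

\begin{lem}[{\bf Chan--Lee--Peachey \cite{CLP}}]\label{lem:CLP}
Let $(N^n,g(t))$, $t>0$, be a complete WPIC1 Ricci flow with Euclidean volume growth and $|Rm|\le C/t$. Suppose that, as $t\to0$, the distances $d_{g(t)}$ converge uniformly to a metric that makes $N$ a metric cone. Then $g(t)$ is the self-similar flow of a gradient expanding Ricci soliton.
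\end{lem}

\section{Gradient expanding Ricci solitons with WPIC1}

In this section $(M^n,g,f)$ is an expander with $Rc\ge0$, and $B_r=B(p,r)$. The first lemma says that a nontrivial subsolution must have large integral at infinity.

\begin{lem}\label{lem:Liouville}
Let $a\ge0$, and let $u\ge0$ be a bounded continuous function with
\[
\Delta_fu+(a+R)u\ge0
\]
in the sense of distributions. Suppose that $\int_{B_r}u\le Cr^{\beta}$ for all $r\ge1$, where $0\le\beta<n-2a$. Then $u\equiv0$.
\end{lem}

\begin{proof}
For $\tau>0$, let $\phi=e^{-\tau F}$ and $U(\tau)=\int_Mu\phi$. The formal adjoint of $\Delta_f$ with respect to the Riemannian measure sends $\phi$ to
\[
\Delta\phi-\operatorname{div}(\phi\na F)=(1+\tau)\big(\tau|\na F|^2-R-\tfrac n2\big)\phi .
\]
We may use $\phi$ as a test function: multiply it by a cutoff $\chi(F/k)$ and let $k\to\infty$, using Lemma \ref{lem:basic} and $\Vol B_r\le Cr^n$. Since $|\na F|^2\le F$ and $R,a\ge0$, we get
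\[
0\le\int_Mu\phi\,\Big[(1+\tau)\big(\tau|\na F|^2-R-\tfrac n2\big)+a+R\Big]\le(1+\tau)\int_Mu\phi\,\big(\tau F-\tfrac n2+a\big).
\]
In other words, $\tau U'+(\frac n2-a)U\le0$, so $\tau^{n/2-a}U(\tau)$ is nonincreasing. On the other hand, $F\ge\rho^2/4$ gives $U(\tau)\le C\tau^{-\beta/2}$ for $\tau\le1$. Thus $\tau^{n/2-a}U(\tau)\to0$ as $\tau\to0$, and $U$ vanishes identically.
\end{proof}

The second lemma says that the Ricci curvature in the radial direction is small on average.

\begin{lem}\label{lem:small}
Let $\nu=\na F/|\na F|$ on $M\setminus\{p\}$. Then
\[
\int_{B_r}\sqrt{R\,Rc(\nu,\nu)}\le Cr^{n-11/4}\qquad\text{for all } r\ge1 ,
\]
where $n\geq 4$ and $C$ depends on the soliton.
\end{lem}

\begin{proof}
By Lemma \ref{lem:basic}, we may apply Lemma \ref{lem:JN} with $s=7/8$ to the metrics $r^{-2}g$, with $v_0$ independent of $r$. Since $R$ is bounded,
\begin{equation}\label{eq:intR}
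\int_{B_r}R\le C\int_{B_r}|Rc|^{7/8}\le Cr^{n-7/4}.
\end{equation}
Let $\chi\geq 0$ be a cutoff function which equals $1$ on $B_r$, vanishes outside $B_{2r}$, and has $|\na\chi|\le1/r$. By \eqref{eq:identities} and Lemma \ref{lem:basic},
\[
2\int_M\chi\,Rc(\na F,\na F)=\int_MR\,\big(\chi\Delta F+\langle\na\chi,\na F\rangle\big)\le C\int_{B_{2r}}R\le Cr^{n-7/4}.
\]
On $B_r\setminus B_{r/2}$ we have $|\na F|\ge r/4$. The Cauchy--Schwarz inequality and \eqref{eq:intR} now bound the integral over this annulus by $Cr^{n-11/4}$. Summing over dyadic annuli finishes the proof.
\end{proof}

We now need a function that measures the failure of WPIC2 and fits both lemmas. The ratio $-Rm(v)/|q(v)|$, used for ancient solutions in \cite{BCW,LN}, has a good reaction term, but Lemma \ref{lem:algebra}(c) does not bound it. The ratio $-Rm(v)/|v|^2$ is bounded by Lemma \ref{lem:algebra}(c), but its reaction term contains a large quadratic error. We interpolate between the two. For $0<\ep<1$, put
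\[
\Psi(v)=|q(v)|+\ep|v|^2,\qquad u_\ep=\max\Big\{0,\ \max_{|v|=1}\frac{-Rm(v)}{\Psi(v)}\Big\},
\]
where $v$ ranges over complex planes. Then $g$ has WPIC2 if and only if $u_\ep\equiv0$.

\begin{prop}\label{prop:defect}
If the expander has WPIC1 and $n\ge4$, then
\begin{equation}\label{eq:bounds}
u_\ep\le C(n)\,\ep^{-1/2}R,\qquad u_\ep\le C(n)\,\ep^{-1}\sqrt{R\,Rc(\nu,\nu)},
\end{equation}
and, in the sense of distributions,
\begin{equation}\label{eq:defect}
\Delta_fu_\ep\ge-(1+R)u_\ep-2(n-1)\ep\,u_\ep^2 .
\end{equation}
\end{prop}

\begin{proof}
For $|v|=1$ we have $\Psi(v)\ge2\sqrt\ep\,|q(v)|^{1/2}$ and $\Psi(v)\ge\ep$. So \eqref{eq:bounds} follows from Lemma \ref{lem:algebra}(b) and (c).

Write $u=u_\ep$. Locally, $u$ is the supremum of a family of functions with uniformly bounded $C^2$ norms, so it is semiconvex. Hence it is twice differentiable almost everywhere, and the singular part of its Hessian is nonnegative. It suffices to check \eqref{eq:defect} at a point $x_0$ of twice differentiability. If $u(x_0)=0$, then $x_0$ is a minimum point and \eqref{eq:defect} is clear.

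Suppose $u(x_0)>0$, and let $v$ be a unit plane at $x_0$ which attains the maximum. Extend $v$ by parallel transport along the geodesics from $x_0$. Then $\Psi(v)$ is constant, and $-Rm(v)/\Psi(v)$ touches $u$ from below at $x_0$. By \eqref{eq:Rm}, at $x_0$,
\begin{equation}\label{eq:barrier}
\Delta_fu\ge-u+\frac{Q(Rm)(v)}{\Psi(v)} .
\end{equation}
The tensor $T=Rm+\ep uI$ satisfies $T(w)\ge-u|q(w)|$ for all planes $w$, with equality at $v$. Since $q$ is invariant under $\mathrm{SO}(n,\C)$, Lemma \ref{lem:Wilking} gives $Q(T)(v)\ge0$. By \eqref{eq:shift},
\[
Q(Rm)(v)\ge-2\ep u\,(Rc\KN g)(v)-2(n-1)\ep^2u^2 .
\]
Next, $\Psi(v')=\Psi(v)$, so the choice of $v$ gives $Rm(v)\le Rm(v')$. Lemma \ref{lem:algebra}(d) then yields $2(Rc\KN g)(v)\le R$. Therefore
\[
Q(Rm)(v)\ge-\ep\big(Ru+2(n-1)\ep u^2\big).
\]
Inserting this in \eqref{eq:barrier} and using $\Psi(v)\ge\ep$, we obtain \eqref{eq:defect}.
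\end{proof}

\medskip
{\bf Proof of Theorem \ref{thm:expander}.}
(a) By Lemma \ref{lem:algebra}(a), $Rc\ge0$, so $R$ is bounded. By the first bound in \eqref{eq:bounds}, we can fix $\ep$ so small that $2(n-1)\ep u_\ep\le\frac14$ on $M$. Then \eqref{eq:defect} gives
\[
\Delta_fu_\ep+\big(\tfrac54+R\big)u_\ep\ge0 .
\]
The second bound in \eqref{eq:bounds} and Lemma \ref{lem:small} give $\int_{B_r}u_\ep\le Cr^{n-11/4}$ for $r\ge1$. Since $n-\frac{11}4<n-\frac52$, Lemma \ref{lem:Liouville} with $a=\frac54$ shows that $u_\ep\equiv0$.

\smallskip
(b) Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the curvature operator, normalized to equal $1$ for $I$. Put $u=\max\{0,-\lambda_1\}$, which is again semiconvex. We have $\lambda_j\ge u$ for $j\geq 2$, so for every unit vector $e$,
\[
Rc(e,e)\ge\lambda_1+\dots+\lambda_{n-1}\ge(n-3)\lambda_2\ge u .
\]
Thus $Rc\ge0$, $u$ is bounded, and $u\le\sqrt{R\,Rc(\nu,\nu)}$. The value of $Rm^\sharp$ on a first eigenvector is a nonnegative combination of the products $\lambda_j\lambda_k$ with $j,k\ge2$, so it is nonnegative. As in \eqref{eq:barrier}, we get $\Delta_fu\ge-u+2u^2\ge-u$ in the sense of distributions. Lemmas \ref{lem:Liouville} and \ref{lem:small} give $u\equiv0$. This completes the proof of Theorem \ref{thm:expander}. \hfill$\square$

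\section{Uniqueness of tangent cones}

In this section $(M^n,g)$ is complete, $n\geq 3$, and $Rc_{n-2}\ge-(n-2)K$ with $K\geq 0$. By averaging, $Rc\ge-(n-1)K$. Fix $p\in M$, and put $\rho=d(p,\cdot)$, $h=\rho^2/2$ and $V(t)=\Vol B(p,t)$. Let $m_t$ be the normalized volume measure on $B(p,t)$. Let $\Theta(t)$ be the ratio of $V(t)$ to the volume of a $t$-ball of constant curvature $-K$; it is nonincreasing and at most $1$.

Under a Ricci bound, the drop of $\Theta$ controls only the square of $\na^2h-g$. The next lemma gives linear control from one side, and this can be summed over infinitely many scales. It starts from the Hessian comparison for intermediate Ricci curvature; see Shen \cite{Sh}.

\begin{lem}\label{lem:Hessian}
Away from the cut locus of $p$, we have $\na^2h\le(1+\mu)g$, where $\mu\ge0$ satisfies
\begin{equation}\label{eq:mu}
\int\mu\,dm_t\le C(n)\big(Kt^2-t(\log\Theta)'(t)\big)\qquad\text{for almost every } t>0 .
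\end{equation}
\end{lem}

\begin{proof}
Let $e_1,\dots,e_{n-2}$ be orthonormal and perpendicular to $\na\rho$. Applying the index lemma to the fields $(t/\rho)e_j(t)$, with $e_j(t)$ parallel, gives
\[
\sum_{j=1}^{n-2}\na^2h(e_j,e_j)\le(n-2)(1+K\rho^2).
\]
Let $b_1,\dots,b_{n-1}$ be the eigenvalues of $(1+K\rho^2)g-\na^2h$ on $\na\rho^\perp$. Their sum is
\[
b=n-\Delta h+(n-1)K\rho^2 .
\]
Any $n-2$ of them have nonnegative sum. Hence $b\ge0$ and $b_j\le b$ for all $j$, and therefore $b_j\ge-nb$ for all $j$. Since $\na\rho$ is an eigenvector of $\na^2h$ with eigenvalue $1$, we may take $\mu=K\rho^2+nb$.

Let $J(\rho,\omega)$ be the volume density in polar coordinates. Before the cut point, $\partial_\rho(\rho J)=J\Delta h$. Integrating, and dropping the nonnegative boundary terms at cut points, we see that the integral of $\Delta h$ over the smooth part of $B(p,t)$ is at least $tV'(t)$. Thus
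\[
\int(n-\Delta h)\,dm_t\le n-\frac{tV'(t)}{V(t)}\le-t(\log\Theta)'(t),
\]
which gives \eqref{eq:mu}.
\end{proof}

Let $P$ be a monomial, with coefficient $1$, in the variables $t_{ab}$, $0\le a<b\le k$. With $y_0=p$, define
\[
\mathcal M_P(r)=\int P\Big(\frac{d(y_a,y_b)}{r}\Big)\,dm_r(y_1)\cdots dm_r(y_k).
\]

\begin{prop}\label{prop:monotone}
Let $0<r_1<r_2$, and suppose that
\[
\delta:=Kr_2^2+\log\frac{\Theta(r_1)}{\Theta(2r_2)}\le1 .
\]
Then $\mathcal M_P(r_2)\le\mathcal M_P(r_1)+C(n,P)\,\delta$.
\end{prop}

\begin{proof}
Put $s_0=r_1/r_2$. For $s\in[s_0,1]$ and $y$ outside the cut locus, let $\Phi_s(y)=\exp_p(s\exp_p^{-1}y)$. Then $s\,\partial_s\Phi_s(y)=\na h(\Phi_sy)$. The map $\Phi_s$ is injective, and by Bishop's comparison its Jacobian on $B(p,r_2)$ is at least $s^ne^{-CKr_2^2}$. Hence
\begin{equation}\label{eq:push}
(\Phi_s)_*m_{r_2}\le e^{CKr_2^2}\,\frac{\Theta(sr_2)}{\Theta(r_2)}\,m_{sr_2}\le e^{C\delta}m_{sr_2}.
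\end{equation}

\noindent{\bf Claim:} There is a function $E\ge0$ with $\iint E\,dm_{r_2}\,dm_{r_2}\le C\delta$ such that, for almost every pair $y,z\in B(p,r_2)$,
\[
\frac{d(y,z)}{r_2}\le\frac{d(\Phi_{s_0}y,\Phi_{s_0}z)}{r_1}+E(y,z).
\]

Let $D(s)=d(\Phi_sy,\Phi_sz)$, and let $\gamma:[0,D(s)]\to M$ be the unit speed minimal geodesic from $\Phi_sy$ to $\Phi_sz$. Apply Lemma \ref{lem:segment} to the indicator function of the cut locus and use \eqref{eq:push}. It follows that, for almost every $(y,z,s)$, the geodesic $\gamma$ is unique and meets the cut locus of $p$ only at a null set of parameters. Since $h$ is locally semiconcave, the singular part of $(h\circ\gamma)''$ is nonpositive. The first variation formula and Lemma \ref{lem:Hessian} now give
\[
sD'(s)\le(h\circ\gamma)'(D(s))-(h\circ\gamma)'(0)\le D(s)+\mathcal F_\mu(\Phi_sy,\Phi_sz).
\]
Integrating $(D/s)'$ over $[s_0,1]$ yields the inequality of the Claim, with
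\[
E(y,z)=\frac1{r_2}\int_{s_0}^1s^{-2}\,\mathcal F_\mu(\Phi_sy,\Phi_sz)\,ds .
\]
By \eqref{eq:push}, Lemma \ref{lem:segment} and \eqref{eq:mu},
\[
\iint E\,dm_{r_2}\,dm_{r_2}\le C\int_{2r_1}^{2r_2}\Big(\int\mu\,dm_t\Big)\frac{dt}t\le C\delta .
\]
This proves the Claim.

Note that $d(p,y)/r_2=d(p,\Phi_{s_0}y)/r_1$. On the cube where all $t_{ab}\in[0,2]$, the monomial $P$ is nonnegative, bounded, Lipschitz, and nondecreasing in each variable. So the Claim and \eqref{eq:push} give
\[
\mathcal M_P(r_2)\le\int P\Big(\frac{d(\Phi_{s_0}y_a,\Phi_{s_0}y_b)}{r_1}\Big)\,dm_{r_2}^{\,k}+C\delta\le e^{Ck\delta}\mathcal M_P(r_1)+C\delta ,
\]
and the proposition follows.
\end{proof}

\medskip
{\bf Proof of Theorem \ref{thm:unique}.}
We first show that each $\mathcal M_P(r)$ has a limit.

\smallskip
{\bf Case 1:} $K=0$ and $M$ has Euclidean volume growth. Then $\Theta$ has a positive limit at infinity, so $\delta\to0$ as $r_1\to\infty$, uniformly in $r_2>r_1$. Proposition \ref{prop:monotone} gives $\limsup_{r\to\infty}\mathcal M_P(r)\le\liminf_{r\to\infty}\mathcal M_P(r)$.

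\smallskip
{\bf Case 2:} $p$ is a point of a noncollapsed limit $X$. Define $\Theta$ and $\mathcal M_P$ on $X$ by means of $\mathcal H^n$. By volume convergence, Proposition \ref{prop:monotone} holds on $X$ whenever $\delta<1$. The function $\Theta$ is positive, nonincreasing and bounded, so $\delta\to0$ as $r_2\to0$, uniformly in $r_1<r_2$. Hence $\limsup_{r\to0}\mathcal M_P(r)\le\liminf_{r\to0}\mathcal M_P(r)$.

\smallskip
In either case, let $(Y,o)$ and $(Y',o')$ be two of the cones in question. By volume convergence, their unit balls have the same value of $\mathcal M_P$ for every $P$. Choose $y_1,y_2,\dots$ independently in $B(o,1)$ according to the normalized measure $\mathcal H^n$, put $y_0=o$, and do the same in $Y'$. Since polynomials are dense among continuous functions on a cube, the two infinite distance matrices have the same law.

We finish as in Gromov's reconstruction theorem \cite{Gr}. Almost every such sequence is dense in the closed unit ball. So there are dense sequences in the two balls, beginning at the vertices, with the same mutual distances. They define an isometry of the closed unit balls which takes $o$ to $o'$. As $Y$ and $Y'$ are metric cones, they are isometric. This finishes the proof of Theorem \ref{thm:unique}. \hfill$\square$

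\section{Tangent cones under a lower PIC1 bound}

{\bf Proof of Theorem \ref{thm:cones}.}
If $Rm+KI$ is WPIC1, then $Rc_2\ge-2K$ by \eqref{eq:pair}. As $n\ge4$, averaging gives $Rc_{n-2}\ge-(n-2)K$. So $Y$ is unique by Theorem \ref{thm:unique}.

Next we construct a Ricci flow coming out of $Y$, by the standard procedure of \cite{SS,ST,Lai}. In both cases (i) and (ii), $(Y,o)$ is a metric cone and a noncollapsed limit of manifolds $(N_j,h_j,o_j)$ on which $Rm+\ep_jI$ is WPIC1, with $\ep_j\to0$. Put $2v_0=\mathcal H^n(B(o,1))$. By the Bishop--Gromov inequality, $\mathcal H^n(B(y,r))\ge2v_0r^n$ for all $y\in Y$ and $r>0$.

Fix $L>4$. For large $j$, volume convergence shows that Lemma \ref{lem:Lai} applies to $L^{-2}h_j$ with $s=L$. Scaling back, we get a Ricci flow on $B(o_j,L^2-2L)\times[0,TL^2]$ along which
\[
|Rm|\le C/t\qquad\text{and}\qquad Rm+CL^{-2}I\ \text{ is WPIC1},
\]
with $C$ and $T$ independent of $L$. Let $L\to\infty$, taking $j=j(L)$ large. By the distance and volume estimates of Simon and Topping \cite{ST} for such local flows, and Hamilton's compactness theorem, a subsequence converges to a complete Ricci flow $(N,g(t))$, $t>0$. This flow has WPIC1 and $|Rm|\le C/t$, and
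\[
d_0-C\sqrt t\le d_{g(t)}\le d_0
\]
for a metric $d_0$ such that $(N,d_0)$ is isometric to $Y$. In particular, $Y$ is the asymptotic cone of each $(N,g(t))$, and by volume convergence $g(t)$ has Euclidean volume growth.

By Lemma \ref{lem:CLP}, $g(t)$ is the flow of an expander. By Theorem \ref{thm:expander}(a), it has nonnegative complex sectional curvature, and hence nonnegative sectional curvature. Therefore $Y$, the limit of $(N,g(t))$ as $t\to0$, is an Alexandrov space of nonnegative curvature. This completes the proof of Theorem \ref{thm:cones}. \hfill$\square$

\section{Further Discussions}

\subsection{Consequences}
The cross-section of the cone $Y$ in Theorem \ref{thm:cones} is an Alexandrov space with curvature at least $1$. Since $Y$ is a noncollapsed limit of manifolds with nonnegative sectional curvature, a theorem of Kapovitch \cite{Ka} shows that the cross-section is homeomorphic to $S^{n-1}$. Theorem \ref{thm:cones} also shows that, under Euclidean volume growth, WPIC1 manifolds and WPIC2 manifolds have exactly the same collection of asymptotic cones.

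\subsection{Limits of the method}
The hypothesis $n\ge4$ enters through Lemma \ref{lem:algebra}(a). In dimension three, a curvature tensor with $(K_{12},K_{13},K_{23})=(-1,1,1)$ has $Rc\ge0$ and $Rc(e_1,e_1)=0$, so parts (a) and (c) of that lemma both fail. Noncollapsing is used in Section 4 to make the drops of $\Theta$ summable, and we prove nothing about collapsed asymptotic cones. We also do not address whether complete ancient solutions with nonnegative isotropic curvature in dimension $n\geq5$ have WPIC2; for results under uniformly positive isotropic curvature, see \cite{ChoLi,BT}.

\end{document}
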